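\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
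\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Finiteness of rank two motivic local systems]{Finiteness of rank two motivic local systems over all genus three curves and all $5$-punctured projective lines, and an application to abelian schemes with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to the mapping class group, only finitely many Zariski dense $\SL_2$-local systems of geometric origin exist on complex curves of genus three. The same holds on $5$-punctured projective lines, with nontrivial unipotent local monodromy. Neither the curve nor the trace field is fixed. Among all types $(g,n)$ with $2g-2+n\le4$, this finiteness fails exactly for $(0,6)$ and $(1,4)$. The cases of genus two and of four punctures are due to Lam; the latter was conjectured by Kontsevich.
\end{abstract}

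\maketitle
\tableofcontents

\section{\bf Introduction}

Fix $g,n\ge0$ with $\chi:=2g-2+n>0$. Let $\Gamma$ be the fundamental group of an oriented surface of genus $g$ with $n$ punctures, and let $\Mod_{g,n}$ be its mapping class group. A \emph{curve of type $(g,n)$} is the complement $U=X\setminus S$ of $n$ points in a smooth projective complex curve of genus $g$. A marking of $U$ identifies local systems on $U$ with representations of $\Gamma$. A local system is \emph{motivic}, or \emph{of geometric origin}, if on a dense open subset it is a subquotient of the cohomology of a smooth proper family.

Denote by $\Mot(g,n)$ the set of conjugacy classes of Zariski dense representations
\[\rho\colon\Gamma\to\SL_2(\C)\]
that have nontrivial unipotent monodromy at every puncture and are motivic on \emph{at least one} marked curve of type $(g,n)$. The group $\Mod_{g,n}$ acts on this set. The traces of such a $\rho$ generate a totally real number field $E$, and by Simpson \cite{Sim92} $\rho$ occurs in an abelian scheme over $U$. For each $\sigma\colon E\to\R$, either the conjugate $\rho^\sigma$ is unitary, or it has a Hodge line bundle $L_\sigma$ on $X$ satisfying the Arakelov inequality
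\begin{equation}\label{eq:arakelov}
0<2\deg L_\sigma\le\chi .
\end{equation}

The finiteness theorems of Faltings \cite{Fal83} and Deligne \cite{Del87} fix both $U$ and $[E:\Q]$. Engel and Tayou \cite{ET23} let the curve vary, for integral variations of Hodge structure with anisotropic monodromy. They still fix the rank over $\Z$, which here means fixing $[E:\Q]$. Without a bound on this degree, there are two contrasting results.

\begin{theorem}[Lam \cite{Lam22}]\label{thm:lam}
For $(g,n)=(2,0)$ and $(0,4)$, only finitely many curves of type $(g,n)$ carry a motivic local system as above, and each carries finitely many.
\end{theorem}

\begin{theorem}[Yang--Zuo \cite{YZ23}, Lam--Litt \cite{LL23}]\label{thm:yz}
Every curve $\PP^1\setminus\{0,1,\lambda,\infty\}$ carries infinitely many rank two motivic local systems whose monodromy is a nontrivial unipotent at $0,1,\lambda$ and the negative of one at $\infty$. Their Hodge line bundles have parabolic degree $1/2$. By \cite{LL23}, their trace fields are real cyclotomic fields of unbounded degree.
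\end{theorem}

The case $(0,4)$ of Theorem \ref{thm:lam} was conjectured by Kontsevich, and goes back to Beauville's six elliptic families \cite{Bea82}. Lam's proof uses that $\chi=2$ forces equality in \eqref{eq:arakelov}, so that the theorem of Viehweg--Zuo \cite{VZ04} on Shimura curves applies. For $\chi\ge3$ the Kodaira--Spencer map can vanish. The variations of Hodge structure on one curve then form continuous families, and one representation can be motivic on a continuous family of curves. Lam and Litt point out that the situation with more punctures is not understood, and they ask about proper curves. We consider the form of Theorem \ref{thm:lam} that makes sense for every type.

\begin{question}\label{q:main}
For which $(g,n)$ is $\Mot(g,n)/\Mod_{g,n}$ finite?
\end{question}

Our main theorem answers this question when $\chi\le4$.

\begin{theorem}\label{thm:main}
Assume $\chi\le4$. Then $\Mot(g,n)/\Mod_{g,n}$ is finite if and only if $(g,n)\ne(0,6),(1,4)$. In particular, it is finite for
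\[(g,n)=(0,5),\ (1,3),\ (2,1),\ (2,2),\ (3,0).\]
\end{theorem}

We say that a polarized abelian scheme has \emph{real multiplication} if a totally real field, of degree equal to the relative dimension, acts on it by self-adjoint endomorphisms up to isogeny.

\begin{corollary}\label{cor:rm}
Consider the non-isotrivial complex abelian schemes with real multiplication and simple generic fibre that are either smooth over a projective curve of genus three, or semistable over $\PP^1$ with at most five bad fibres. Their relative dimension is bounded by an absolute constant. With six bad fibres it is unbounded.
\end{corollary}

Theorem \ref{thm:main} is deduced from a statement that holds for all types.

\begin{theorem}\label{thm:general}
Fix $(g,n)$ and $\varepsilon>0$. Call a non-unitary conjugate $\rho^\sigma$ \emph{steep} if $4\deg L_\sigma>\chi$, or if $4\deg L_\sigma=\chi$ and $n\le3$. The elements of $\Mot(g,n)$ with at least $\varepsilon[E:\Q]$ steep conjugates form finitely many $\Mod_{g,n}$-orbits.
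\end{theorem}

Uniformity in the curve comes from a height bound that does not depend on the trace field and allows unipotent elements.

\begin{theorem}\label{thm:height}
Fix $(g,n)$ and a finite set $\Gamma_0\subset\Gamma$. There is a constant $C$ such that every $\Mod_{g,n}$-orbit in $\Mot(g,n)$ contains a $\rho$ for which all $\tr\rho(\gamma)$, $\gamma\in\Gamma_0$, have absolute logarithmic Weil height at most $C$.
\end{theorem}

\begin{remark}
The proofs give no explicit bounds. They do not decide Question \ref{q:main} for projective curves of genus at least four. For large genus the method meets a real obstacle: the compact families of Deroin--Tholozan \cite{DT19} pull back to algebraic families of variations of Hodge structure.
\end{remark}

\section*{\bf Structure of the paper}

\subsection*{The idea}
All conjugates of a motivic representation are variations of Hodge structure on the same curve. Integral points of bounded height cannot keep a positive proportion of their conjugates on an analytic set of smaller dimension than their Zariski closure. An infinite sequence of orbits therefore produces an \emph{algebraic} curve of representations, all having a line subbundle of large degree on one Riemann surface. We rule out such a curve by examining one of its ends.

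\subsection*{The technical steps}
Section \ref{sec:height} proves Theorem \ref{thm:height}. As in \cite{Del87} and \cite{ET23}, it starts from the Schwarz lemma; the additional work concerns the parts of the curve that enter a cusp of a Hilbert modular variety. Section \ref{sec:def} places the loci of variations of Hodge structure in one o-minimal family as the curve degenerates. Section \ref{sec:curves} excludes algebraic curves. It uses the tree of Culler--Shalen \cite{CS83}, and the passage from projective structures to maps into trees follows the idea of Dumas \cite{Dum17} for unbranched structures. Section \ref{sec:proofs} concludes with an auxiliary polynomial in the manner of Bombieri--Pila \cite{BP89}. Unitary conjugates are handled by Breuillard's height gap \cite{Bre11}, used as in the arithmetic Margulis lemma of \cite{FHR22}.

\section*{Conventions and notation}
\begin{itemize}
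\item $\omega$ and $T$ are the canonical and tangent bundles of $X$.
\item $\mathfrak X$ is the $\SL_2$-character variety of $\Gamma$ over $\Q$, embedded in affine space by finitely many traces.
\item $d=[E:\Q]$, and $\av{a}=\frac1d\sum_\sigma a_\sigma$ is the average over the embeddings of $E$.
\item $a\lesssim b$ means $a\le Cb$. For a sequence $(U_j,\rho_j)$, the constant is independent of $j$ and $\sigma$, and the index $j$ is usually omitted.
\item \emph{Definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$.
\end{itemize}

\section{\bf Period maps and potentials}

\subsection{Period maps}
\begin{definition}
A representation $\rho\colon\Gamma\to\SL_2(\C)$ with unipotent local monodromy is \emph{$b$-branched} on a marked curve $U$ if there is a nonconstant $\rho$-equivariant holomorphic map $f\colon\widetilde U\to\PP^1$ such that
\begin{enumerate}
\item its critical divisor $D$ on $U$ has degree $b$;
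\item in a coordinate $x$ at each puncture, $f$ is a M\"obius transform of $\log x$ plus a holomorphic function of $x$.
\end{enumerate}
\end{definition}

Equivalently, the Deligne extension $V$ of $\rho$ has a line subbundle $L$ of degree $(\chi-b)/2$ whose second fundamental form $L\to L^{-1}\otimes\omega(S)$ is nonzero and has no zero on $S$. The divisor of this form is $D$.

Let $\rho\in\Mot(g,n)$ be motivic on $U$. We use only two consequences of geometric origin, for which see \cite{Del87}. The traces of $\rho$ are algebraic integers, and each $\rho^\sigma$ underlies a polarized complex variation of Hodge structure on $U$. A non-unitary $\rho^\sigma$ can be conjugated into $\SL_2(\R)$ so that it has a nonconstant period map $f_\sigma\colon\widetilde U\to\HH$. By the nilpotent orbit theorem it is $b_\sigma$-branched, where $b_\sigma=\chi-2\deg L_\sigma$. Hence $\rho^\sigma$ is steep exactly when $b=b_\sigma$ satisfies
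\begin{equation}\label{eq:steep}
2b<\chi,\qquad\text{or}\qquad 2b=\chi\ \text{ and }\ n\le3 .
\end{equation}
Put $y_\sigma=\im f_\sigma$ and $\lambda_\sigma=|f_\sigma'|/y_\sigma=|\nabla\log y_\sigma|$. Then
\begin{equation}\label{eq:area}
\Delta\log y_\sigma=-\lambda_\sigma^2,\qquad \int_U\lambda_\sigma^2=4\pi\deg L_\sigma\le2\pi\chi .
\end{equation}
By the Schwarz lemma, $\lambda_\sigma$ is bounded at the centre of any coordinate disc of fixed radius in $U$.

\subsection{A gradient estimate}
\begin{lemma}\label{lem:pot}
Let $v$ be an integrable function on a compact Riemann surface. Assume that $\Delta v$ is a measure of total variation at most $M$.
\begin{enumerate}
\item For $a<a'$ we have $\int_{a<v<a'}|\nabla v|^2\le M(a'-a)$.
\item If $|\Delta v|\le M$ on an embedded unit disc, then $|\nabla v|\le CM$ on the disc of radius $1/2$. The constant $C$ is absolute.
\end{enumerate}
\end{lemma}

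\begin{proof}
For smooth $v$, part (1) follows by integrating $\Delta v$ against $\min(\max(v,a),a')-a$. The general case follows by heat flow regularization.

For (2), take $M=1$. On the disc, $v$ is a harmonic function plus a function of bounded $C^1$-norm. Let $o(r)$ be the oscillation of $v$ on $|x|\le r$. For $\frac12\le r<r'\le\frac34$, part (1) and the mean value inequality give
\[\sup_{|x|\le r}|\nabla v|\le C\,\frac{1+\sqrt{o(r')}}{r'-r}.\]
Thus $o(r)\le\frac18o(r')+C'(r'-r)^{-2}$. Iterating along $r_k=\frac34-2^{-k-3}$ bounds $o(5/8)$ by an absolute constant. Now apply the displayed inequality once more.
\end{proof}

\section{\bf A uniform bound for heights}\label{sec:height}

Let $\rho_j\in\Mot(g,n)$ be motivic on $U_j$. After passing to a subsequence, $U_j$ converges to a stable curve. We write $U_j$ in a plumbing chart $\mathcal P$ centred at that curve, with a parameter $t_e\to0$ for each node $e$. We mark $U_j$ by choosing $\arg t_e\in[0,2\pi)$, which changes $\rho_j$ by a mapping class. We call the result a \emph{normalized sequence}. The following proposition implies Theorem \ref{thm:height}.

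\begin{proposition}\label{prop:height}
A normalized sequence has a subsequence along which $\av{\log^+|\tr\rho^\sigma(\gamma)|}$ is bounded for each $\gamma\in\Gamma$.
\end{proposition}

The curve $U$ is a union of compact \emph{thick pieces} $Y_v$ of bounded geometry, punctured discs around $S$, and \emph{necks}
\[A_e=\{w\in\C/2\pi\Z:\ 0\le\im w\le r_e\},\qquad r_e=-\log|t_e|.\]
On thick pieces and necks we have $\lambda_\sigma\lesssim1$. Fix points $x_v\in Y_v$. If $A_e$ joins $Y_v$ to $Y_{v'}$, let $\delta_e$ be a path from $x_v$ to $x_{v'}$ made of a vertical segment of $A_e$ and two paths of bounded length. Each fixed $\gamma\in\Gamma$ is a product of boundedly many paths $\delta_e^{\pm1}$ and loops of bounded length in thick pieces. We shall replace $f_\sigma(x_v)$ by points that these paths move a bounded amount on average.

\subsection{Step 1). Depth in a cusp}
The algebra $E[\rho(\Gamma)]$ is a quaternion algebra. If it is a division algebra, then $\pm\rho(\Gamma)$ has no nontrivial unipotent element, and we put $F=1$.

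Otherwise $\rho(\Gamma)\subset\SL_2(E)$ preserves an $\mathcal O_E$-lattice $\Lambda$, and no conjugate is unitary. The period maps take values in the upper or the lower half plane; we write the formulas for the upper one. For $\xi\in\PP^1(E)$ choose a basis $e_1,e_2$ of determinant one with $\xi=\infty$, and write $\Lambda\cap Ee_1=\mathfrak ae_1$. In these coordinates put
\[F_\xi=\Bigl(\frac{N(\det\Lambda)}{N(\mathfrak a)^2}\prod_\sigma y_\sigma\Bigr)^{1/d}.\]
This function on $\widetilde U$ does not depend on the basis. It has two standard properties.

First, $F_\xi F_{\xi'}\le1$ for $\xi\ne\xi'$. Indeed, if $\delta=\det(e_1,e_1')$, then $y_\sigma y'_\sigma\le|\delta^\sigma|^{-2}$ and $\mathfrak a\mathfrak a'\delta\subset\det\Lambda$. Second, if the translation by $c\in E^\times$ preserves $\Lambda$, then $c\in\mathfrak a^2(\det\Lambda)^{-1}$. Hence
\begin{equation}\label{eq:transl}
\av{\log(y_\sigma/|c^\sigma|)}\le\log F_\xi .
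\end{equation}

The function $F=\max(1,\sup_\xi F_\xi)$ descends to $U$, and $|\nabla\log F|\le\av{\lambda_\sigma}$. On each component of $\{F>1\}\subset\widetilde U$ it equals a single $F_\xi$.

\begin{lemma}\label{lem:lip}
On any subannulus of length $s$ of a neck, $\max F\lesssim\min F+s$.
\end{lemma}

\begin{proof}
The function $G=F-\log F$ is of class $C^{1,1}$ and comparable to $F$. Where $F>1$, formula \eqref{eq:area} gives
\[\Delta G=-(F-1)\av{\lambda_\sigma^2}+F|\nabla\log F|^2\le\av{\lambda_\sigma^2}.\]
Elsewhere $G=1$. Since $G\ge1$, the inequality extends across the punctures. So $\Delta G$ has total variation at most $4\pi\chi$ on $X$.

Let $a$ be the maximum of $G$ on the subannulus. By Lemma \ref{lem:pot}(1) and Cauchy--Schwarz, two circle averages of $G$ there differ by $O(\sqrt{as})$. On each circle $G$ is comparable to its average. Thus $a\lesssim\min G+\sqrt{as}$, which proves the lemma.
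\end{proof}

\subsection{Step 2). Period maps contract deep in a cusp}
Put $F_v=F(x_v)$. After passing to a subsequence, each $F_v$ is bounded or tends to infinity, and each $r_e/F_v$ converges in $[0,\infty]$. If $F_v\to\infty$, let $\xi_v$ be the cusp that realizes $F$ at a given lift of $x_v$.

\begin{lemma}\label{lem:contract}
For every $\sigma$ we have $\lambda_\sigma\lesssim1/F_v$ on $Y_v$. If $F_v\to\infty$, then $\pi_1(Y_v)$ eventually acts by translations fixing $\xi_v$.
\end{lemma}

\begin{proof}
We may assume $F_v\to\infty$. Remove from $U$ the necks with $r_e/F_v\not\to0$, and let $W$ be the component containing $Y_v$. Let $W^+$ be $W$ together with a collar of length $R=c_0F_v$ at each boundary circle. If the constant $c_0>0$ is small, the collars are disjoint, and Lemma \ref{lem:lip} gives $F\gtrsim F_v$ on $W^+$ outside the punctured discs. So the monodromy of $W^+$ fixes $\xi_v$. Put $\xi_v=\infty$. The monodromy then acts by maps $z\mapsto uz+c$, where $u$ is a unit of $\mathcal O_E$, and the form $d\log y_\sigma$ is well defined on $W^+$.

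Let $\phi$ equal $1$ on $W$ and decrease linearly to $0$ along the collars. Multiply $\Delta\log y_\sigma=-\lambda_\sigma^2$ by $\phi^2$ and integrate by parts. The punctures have capacity zero, so we get
\[\int\phi^2\lambda_\sigma^2\le4\int|\nabla\phi|^2\lesssim1/R .\]
The function $\lambda_\sigma^2$ is subharmonic. Hence paths of bounded length in the thick pieces of $W$ have $\lambda_\sigma$-length $O(R^{-1/2})$, and vertical segments in its necks have $\lambda_\sigma$-length $O(\sqrt{r_e/R})$. Both bounds tend to zero. For each of finitely many generators of $\pi_1(W)$, all conjugates of the algebraic integer $u-1$ therefore tend to zero. So $u=1$ eventually.

Now $y=y_\sigma$ is a positive harmonic function on $W^+$, and $y=(1+o(1))y(x_v)$ on the thick pieces of $W$. Its circle averages are linear on the collars and on the punctured discs. By positivity, their outward slopes are at least $-2y(x_v)/R$ on collars and nonnegative at punctures. The slopes sum to zero, so all of them are $O(y(x_v)/R)$. It follows that $y\lesssim y(x_v)$ on the collars. Near the middle of a collar, $y$ differs from its circle average by $O(e^{-R/3}y(x_v))$ in $C^2$-norm.

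Interpolate $y$ to a constant over a unit length at the middle of each collar, cut there, and attach a disc. We obtain a function on a compact Riemann surface whose Laplacian has total variation $O(y(x_v)/R)$. Lemma \ref{lem:pot}(2) gives $|\nabla y|\lesssim y(x_v)/R$ on $Y_v$.
\end{proof}

\subsection{Step 3). Proof of Proposition \ref{prop:height}}
Unitary conjugates have bounded traces, so we consider only the others. If $F_v$ is bounded, put $p_v^\sigma=f_\sigma(x_v)$. Otherwise use coordinates with $\xi_v=\infty$ and put
\[p_v^\sigma=\re f_\sigma(x_v)+i\,y_\sigma(x_v)/F_v .\]
This definition is equivariant in the lift of $x_v$. By Lemma \ref{lem:contract}, loops of bounded length in $Y_v$ move $p_v^\sigma$ by $O(1)$. It remains to show that
\begin{equation}\label{eq:edge}
\av{\dist(p_v^\sigma,p_{v'}^\sigma)}\lesssim1
\end{equation}
at the two ends of a lift of $\delta_e$. Let $\gamma_e$ be the loop around $A_e$. In each case below we use that a holomorphic function on an annulus has the same average over all circles.

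\emph{Case (a): $\tr\rho(\gamma_e)\ne\pm2$.} By Lemma \ref{lem:contract}, $F_v$ and $F_{v'}$ are bounded. Put $\tau_e^\sigma=|\tr\rho^\sigma(\gamma_e)^2-4|$. Then $\tau_e^\sigma\lesssim1$, and $\av{\log\tau_e^\sigma}\ge0$ by integrality.

Both endpoints are moved by $O(1)$ under $\gamma_e$. They therefore lie within $\frac12\log^+(1/\tau_e^\sigma)+O(1)$ of its fixed point or axis. In the hyperbolic case, normalize $\gamma_e$ as $z\mapsto e^\ell z$. Then $\log f_\sigma-\ell w/2\pi$ is holomorphic on $A_e$. So $\log|f_\sigma|$, which is the projection to the axis, differs by $O(1)$ between the endpoints. In both cases
\begin{equation}\label{eq:casea}
\dist(p_v^\sigma,p_{v'}^\sigma)\le\log^+(1/\tau_e^\sigma)+O(1),
\end{equation}
and \eqref{eq:edge} follows.

\emph{Case (b): $\rho(\gamma_e)=\pm1$.} The map $f_\sigma$ is defined on $A_e$. It sends the boundary circles into hyperbolic discs of radii $O(1/F_v)$ and $O(1/F_{v'})$ about $f_\sigma(x_v)$ and $f_\sigma(x_{v'})$. These discs are convex in the Euclidean sense, so both contain the common average. It follows that $F_v$ and $F_{v'}$ are comparable, and that $\xi_v=\xi_{v'}$ if they tend to infinity. In that case the real parts of the two endpoints differ by $O(y_\sigma(x_v)/F_v)$. Hence $\dist(p_v^\sigma,p_{v'}^\sigma)\lesssim1$.

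\emph{Case (c): $\pm\rho(\gamma_e)$ is a nontrivial unipotent.} Put its fixed point $\xi$ at $\infty$, so that it is the translation by some $c\in E^\times$. Set $\kappa_v^\sigma=y_\sigma(x_v)/F_v$. Lemma \ref{lem:contract} gives $|f_\sigma'|\lesssim\kappa_v^\sigma$ along paths of bounded length from $x_v$ in $Y_v$. In particular $|c^\sigma|\lesssim\kappa_v^\sigma$. On the other hand, \eqref{eq:transl} gives
\[\av{\log(\kappa_v^\sigma/|c^\sigma|)}\le\log(F_\xi(x_v)/F_v)\le0 .\]
Therefore $\av{\,|\log(\kappa_v^\sigma/|c^\sigma|)|\,}\lesssim1$ and $F_\xi(x_v)\gtrsim F_v$. So $\xi=\xi_v$ if $F_v\to\infty$. In all cases $p_v^\sigma$ is within $O(1)$ of $\re f_\sigma(x_v)+i\kappa_v^\sigma$. The same statements hold at $v'$.

Finally, $f_\sigma-c^\sigma w/2\pi$ is holomorphic on $A_e$. So the real parts of the two endpoints differ by $O(\kappa_v^\sigma+\kappa_{v'}^\sigma)$. This gives $\dist(p_v^\sigma,p_{v'}^\sigma)\lesssim1+|\log(\kappa_v^\sigma/\kappa_{v'}^\sigma)|$, and \eqref{eq:edge} follows. \qed

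\section{\bf Definability along a degeneration}\label{sec:def}

We keep a normalized sequence and view $U_j$ as a point of $\mathcal P$.

\begin{proposition}\label{prop:def}
For each $b$ there is a definable set $\mathcal N\subset\mathcal P\times\mathfrak X(\C)$ such that
\begin{enumerate}
\item if $(U,\rho)\in\mathcal N$, then $U$ is smooth, and $\rho$ is irreducible and $b$-branched on $U$ for some marking;
\item for large $j$, $\mathcal N$ contains $(U_j,\rho_j^\sigma)$ whenever $\rho_j^\sigma$ is non-unitary and $b_\sigma=b$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may fix the multiplicities $m_1,\dots,m_l$ of the critical points, and we regard these points as additional marked points. The space $\overline M_{g,n+l}\times_{\overline M_{g,n}}\mathcal P$ is proper over $\mathcal P$. So it suffices to work in a small plumbing chart $\mathcal P'$ about a point of its central fibre.

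Restrict the arguments of the plumbing parameters of $\mathcal P'$ to $[0,2\pi)$. Each $t_e$ is a unit times a monomial in these parameters, so it has a bounded continuous argument on this region. The resulting continuous marking differs from our normalized one by boundedly many Dehn twists. These act algebraically on $\mathfrak X$, so we may use the continuous marking.

\emph{Step 1). The Schwarzian derivatives are bounded.} Consider projective connections on the fibres over $\mathcal P'$ whose coefficient, in the coordinate $\log x$, is holomorphic at the marked points and nodes. They form a torsor under $\omega_{\log}^2$. Since $H^1(\omega_{\log}^2)=0$ on stable pointed curves, the global ones form a trivial holomorphic affine bundle of finite rank over $\mathcal P'$. The Schwarzians of our period maps are points of this bundle.

To bound them, it suffices to bound them on one small fixed disc in each component of the central curve. Choose a holomorphic family of sections $\varphi$ of $\omega_{\log}^3$ that is nonzero on each component. Choose the discs away from the zeros of $\varphi$ and from the special points. The function $\log(\lambda_\sigma^2/|\varphi|^{2/3})$ has Laplacian $2\lambda_\sigma^2$ plus point masses of bounded total variation. By \eqref{eq:area} and Lemma \ref{lem:pot}(2), the function $v=\log\lambda_\sigma^2$ has bounded gradient on smaller discs. The Schwarzian is the holomorphic function $v_{xx}-\frac12v_x^2$. It is bounded as a distribution, hence locally bounded.

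\emph{Step 2). The monodromy is definable.} Restrict to a compact set of connections containing these Schwarzians. Transport across a thick piece is analytic in all parameters. On a neck $xy=t$ the equation is a system
\[\mathcal D\psi=A\psi,\qquad \mathcal D=x\partial_x-y\partial_y,\]
where the $2\times2$ matrix $A$ is holomorphic in $x,y$ and the parameters.

Consider $A-\mathcal D$ on the Banach space of $\C^2$-valued series $c_0+\sum_{k>0}(c_kx^k+c_{-k}y^k)$ with $\sum|c_k|<\infty$. This operator has compact resolvent and is holomorphic in the parameters, including at $t=0$. For $t\ne0$, Floquet theory identifies its eigenvalues with the numbers $\beta$ such that $e^{2\pi i\beta}$ is an eigenvalue of the monodromy around the neck, with the same multiplicities.

Near a given parameter with $t=0$, choose a tall rectangle of width one whose boundary misses the spectrum. Its spectral projector is holomorphic and has rank two. A holomorphic basis $G$ of the image satisfies $(A-\mathcal D)G=GB$ for a holomorphic matrix $B$. For $t\ne0$, $Gx^B$ is a fundamental matrix. Transport across the neck is therefore
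\[G|_{y=1}\;\exp(B\log t)\;(G|_{x=1})^{-1}.\]
After shrinking $\mathcal P'$, finitely many such neighbourhoods suffice.

This expression is definable on the set where $|\im\beta|\cdot\bigl|\log|t|\bigr|\le C$ for the eigenvalues $\beta$ of $B$, because $\im(\beta\log t)$ is bounded there. Our period maps satisfy this condition for a suitable $C$. Indeed, by the Schwarz lemma the translation length of the monodromy around the neck is $O(1/\bigl|\log|t|\bigr|)$.

\emph{Step 3). The local conditions.} Require exponent difference $0$ at $S$. At the $i$-th additional point require exponent difference $m_i+1$ and trivial projective monodromy. Take the irreducible $\SL_2$-lifts of the monodromy that are unipotent at $S$. These conditions are definable, and they make the developing map $b$-branched. Projection to $\mathcal P\times\mathfrak X(\C)$ gives $\mathcal N$.
\end{proof}

\section{\bf Algebraic curves of branched projective structures}\label{sec:curves}

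In this section the marked curve $U=X\setminus S$ is fixed, and no arithmetic is used. We prove the following theorem.

\begin{theorem}\label{thm:curves}
Assume that $b$ satisfies \eqref{eq:steep}. Then an algebraic curve in $\mathfrak X_\C$ contains at most countably many irreducible representations that are $b$-branched on $U$.
\end{theorem}

\subsection{A mean value inequality}
Fix a smooth conformal metric of area one on $X$. For a meromorphic quadratic differential $\varphi$, put $\|\varphi\|=\exp\int_X\log|\varphi|$. If $\varphi\ne0$ has at most $N$ poles, counted with multiplicity, then Green's formula gives
\begin{equation}\label{eq:green}
\log|\varphi(x)|=\log\|\varphi\|+\sum_p\operatorname{ord}_p(\varphi)\log\dist(x,p)+O_N(1).
\end{equation}
So, with at most $N$ poles, $\|\varphi_j\|\to0$ is equivalent to convergence to zero in measure. Also, a sequence with $\|\varphi_j\|$ bounded has a subsequence that converges locally uniformly away from the limits of its poles.

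\begin{lemma}\label{lem:mvt}
Let $\varphi_t$, $t\in[t_0,t_1]$, be a $C^1$ family of meromorphic quadratic differentials. Assume that the poles of $\varphi_t$ and $\dot\varphi_t$ are bounded by a continuous family $P_t$ of effective divisors of degree $N$. Then
\[\|\varphi_{t_1}-\varphi_{t_0}\|\le C_N\,(t_1-t_0)\sup_t\|\dot\varphi_t\|.\]
\end{lemma}

\begin{proof}
Suppose that an open disc $B$ always contains at most $m$ points of $P_t$. We prove the inequality by induction on $m$, with a constant depending on $N$, $m$ and $B$. The case $m=N$ is the lemma.

If $m=0$, choose $x$ well inside $B$ and at a definite distance from the zeros of $\varphi_{t_1}-\varphi_{t_0}$. Integrate $\dot\varphi_t(x)$ and use \eqref{eq:green}.

If $m>0$, choose discs $B_0,B_1,B_2$ with disjoint closures in $B$. For $i=1,2$, let $I_i$ be the set of times at which $\overline B_i$ contains $m$ points. These two sets are closed and disjoint. So there is a subdivision $t_0=s_0<\dots<s_k=t_1$, with interior points in $I_1\cup I_2$, such that each open subinterval misses $I_1$ or misses $I_2$. On each subinterval the induction hypothesis applies to $B_1$ or to $B_2$.

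At the interior points of the subdivision, $B_0$ contains no pole. Choose $x$ well inside $B_0$, at a definite distance from $P_{t_0}$, $P_{t_1}$ and the zeros of $\varphi_{t_1}-\varphi_{t_0}$. By \eqref{eq:green},
\[\|\varphi_{t_1}-\varphi_{t_0}\|\lesssim\sum_i|\varphi_{s_{i+1}}(x)-\varphi_{s_i}(x)|\lesssim\sum_i\|\varphi_{s_{i+1}}-\varphi_{s_i}\|\lesssim(t_1-t_0)\sup_t\|\dot\varphi_t\|.\qedhere\]
\end{proof}

\subsection{Step 1). The family near an end}
Suppose that Theorem \ref{thm:curves} fails. Then there is an algebraic family $\rho_z$ of irreducible representations over a smooth connected curve $Z$, with nonconstant character and unipotent local monodromy, such that uncountably many $\rho_z$ are $b$-branched.

Put $k=(\chi-b)/2>0$. The Deligne extensions $V_z$ form a holomorphic family, and each has at most one line subbundle of positive degree. The closed analytic set
\[\{(z,L)\in Z\times\operatorname{Pic}^kX:\ \operatorname{Hom}(L,V_z)\ne0\}\]
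has uncountable image in $Z$, so it surjects onto $Z$. The analogous set for $k+1$ misses the $b$-branched points, so its image is discrete. Hence, outside a discrete subset of $Z$, the $\rho_z$ are $b$-branched, by maps that depend holomorphically on $z$. Their critical divisors extend to a holomorphic map $Z\to\operatorname{Sym}^bX$.

Choose an end of $Z$ at which some trace has a pole, with local parameter $\varpi=e^{-t}$. Write $\rho_t,f_t,D_t$, and use a dot for $\partial_t$. After rotating $\varpi$, no large real $t$ is exceptional. Let $\K$ be the field of meromorphic germs in $\varpi$, with valuation ring $\mathcal O$. The group $\Gamma$ acts on the Bruhat--Tits tree $\T$ of $\SL_2(\K)$. It has no fixed point and preserves the parity of vertices.

Write a point $m\in\T$ as $\mathsf g\,m_a$, where $\mathsf g\in\GL_2(\K)$ and $m_a$, $a\in\R$, lies on the standard apartment. Associate to it the point $m(t)=\mathsf g(t)\cdot(0,e^{-a\re t})$ of upper half space $\HH^3$. Then
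\[\dist(m(t),m'(t))=\re t\cdot\dist(m,m')+O(1).\]

Use coordinates from a fixed projective structure on $X$, and let $Q_t$ be $-2$ times the Schwarzian of $f_t$. It is a quadratic differential with poles bounded by $2(S+D_t)$. The vector $\psi=(f_t,1)/\sqrt{f_t'}$ solves $\psi''=Q_t\psi/4$. Let $\Psi_t$ be the matrix with columns $\psi,\psi'$, and put $o=(0,1)\in\HH^3$.

A \emph{limit} will mean a limit, along a nonprincipal ultrafilter, over a sequence of non-exceptional $t$ with $\re t\to\infty$ and $\im t$ bounded. Each limit has a divisor $D=\lim D_t$ on $X$.

\subsection{Step 2). The map to the tree}
\begin{lemma}\label{lem:tree}
For every limit, $Q_t/t^2$ converges away from $S\cup D$ to a nonzero quadratic differential $q$ with at most simple poles. The maps $x\mapsto\Psi_t(x)o$, with distances divided by $\re t$, converge there to an equivariant map $\Phi$ into $\T$. Where $q=d\zeta^2\ne0$, the map $\Phi$ is locally a unit speed geodesic composed with $\re\zeta$. The differential $q$ is the same for all limits.
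\end{lemma}

\begin{proof}
Fix a point $x_0\in\widetilde U$ not over $D$, and first use the scale
\[M=\re t+\|Q_t\|^{1/2}+\dist(o,\Psi_t(x_0)o).\]
Let $q=\lim Q_t/M^2$. The limit of $(\HH^3,\dist/M,o)$ is an $\R$-tree $\mathbb T$ on which $\Gamma$ acts. Away from $S\cup D$ we get an equivariant, locally Lipschitz map $\Phi$ into $\mathbb T$. It is constant if $q=0$.

Near a point where $q=d\zeta^2\ne0$, the Liouville--Green approximation \cite[Ch.~6]{Olv74} gives scalar solutions $\psi_\pm$ with
\begin{equation}\label{eq:wkb}
\psi_\pm'/\psi_\pm=\pm M(\zeta'+o(1))/2 .
\end{equation}
This gives the local description of $\Phi$. In particular, $\dist(m,\Phi)$ is subharmonic for every $m\in\mathbb T$.

We claim that $\dist(m,\Phi)$ is bounded near a point of $D\setminus S$. Let $\theta$ be the monic polynomial defining $D_t$ in a small disc about the point. Then $Y=\sqrt\theta\,\psi$ is holomorphic on the whole disc. Away from the centre, the norms of $(Y,Y')$ and of $\Psi_t$ in the Hermitian metrics representing $m$ are comparable. The maximum principle proves the claim.

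At a puncture, let $N$ be the logarithm of the local monodromy, and let $m$ come from a vertex of $\T$ that this monodromy fixes. Then $N$ is bounded in the metrics $m(t)$. The same argument applies to the holomorphic vector $Y=\exp(-N\log x/2\pi i)\sqrt{\theta/x}\,\psi$. So $\dist(m,\Phi)$ is bounded near the puncture for this $m$.

Let $\T'$ be the image of $\T$ in $\mathbb T$. It is a point if $t=o(M)$, and a rescaled copy of $\T$ otherwise. The function $\dist(\Phi,\T')$ is bounded and subharmonic on $X\setminus(S\cup D)$, so it is constant.

Suppose that $\T'=\{o\}$. Then $\dist(o,\Phi)$ is constant, which forces $q=0$. By the choice of $M$, the map $\Phi$ is a constant at distance one from $o$. Both points are fixed by $\Gamma$. So, in a unitary basis depending on $t$, each $\rho_t(\gamma)$ has entries at most $e^{o(M)}$ and lower left entry at most $e^{-M+o(M)}$. The traces of commutators are then $2+O(e^{-M/2})$. They are meromorphic in $\varpi$ and $t=o(M)$, so they equal $2$. This contradicts irreducibility.

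Thus $M\lesssim\re t$, and we may take $M=\re t$. If $\dist(\Phi,\T)$ were positive, the projection of $\Phi$ to $\T$ would be a constant fixed by $\Gamma$. So $\Phi$ maps into $\T$. For the same reason $q\ne0$. Bounded subharmonic functions have locally finite energy, so $q$ is integrable and has at most simple poles.

Let $\Phi_1,\Phi_2$ come from two limits, with differentials $q_1,q_2$. Near a point where they differ,
\[\dist(\Phi_1,\Phi_2)=\dist(\Phi_1,m)+\dist(m,\Phi_2),\]
with $m$ the midpoint of the two values. So this bounded function is subharmonic, hence constant. If it is zero, then $q_1=q_2$. Otherwise differentiate the displayed identity and use that $q_i=(2\partial\dist(m,\Phi_i))^2$ almost everywhere.
\end{proof}

\subsection{Step 3). The limiting vector field}
Fix a limit. Let $h$ be the distance from $\Phi$ to the set of even vertices. It extends to a continuous function $X\to[0,1]$. Let $\Sigma$ be the union of $S$, $D$ and the zeros of $q$. Choose $a\in(0,1)\setminus h(\Sigma)$, and put
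\[X_0=\{h\le a\},\qquad X_1=\{h\ge a\},\qquad\mathfrak c=\{h=a\}.\]
The set $\mathfrak c$ is a union of smooth closed curves. It is nonempty because $\Gamma$ fixes no vertex. Near $\mathfrak c$, the form $\eta=2\partial h$ is a holomorphic square root of $q$.

\begin{lemma}\label{lem:field}
There are sections $\tilde u_i$ of $T(D-S)$ near $X_i$, $i=0,1$, with $\tilde u_0-\tilde u_1=1/\eta$ along $\mathfrak c$. Writing $\tilde u$ for either of them, we have
\begin{equation}\label{eq:R}
\lim\dot Q_t/t=R:=2q\tilde u'+q'\tilde u .
\end{equation}
\end{lemma}

\begin{proof}
Cover $X_0$ and $X_1$ by finitely many small discs, so that the closures of the overlaps avoid $\Sigma$. On a lift of a disc for $X_i$, the map $\Phi$ stays within distance $1-\epsilon$ of one vertex $\mathsf g\,m_0$ of parity $i$, for a fixed $\epsilon>0$. Put
\[f=\mathsf g^{-1}f_t,\qquad u=\dot f/f' .\]
Write $f=Y_1/Y_2$ with $Y_1,Y_2$ holomorphic and without common zeros. Then $u=(\dot Y_1Y_2-Y_1\dot Y_2)/(Y_1'Y_2-Y_1Y_2')$. So $u$ is a vector field with poles bounded by $D_t$.

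A change of the lift or of $\mathsf g$ changes $f$ by an element of $\GL_2(\mathcal O)$, whose $t$-derivative is $O(|\varpi|)$. Away from $\Sigma$ it changes $u$ by
\[O\Bigl(|\varpi|\,\frac{1+|f|^2}{|f'|}\Bigr)=O(|\varpi|^{\epsilon/2}),\]
because the logarithm of the fraction is at most $\dist(\mathsf g(t)o,\Psi_to)$.

On a disc about a puncture, the vertex is fixed by the local monodromy. We can choose $\mathsf g$ so that $f=c\log x+f_0$, with $c\in\mathcal O$ and $f_0$ single-valued. There we use $u=\dot f_0/f'$ instead. This is a section of $T(D_t-S)$, and the change has the same exponentially small size.

Near $\mathfrak c$, choose the two frames so that $\Phi=m_h$ in the even one and the odd coordinate is $e^tf$. In the even frame the two rows of $\Psi_t$ have sizes $e^{-th/2+o(t)}$ and $e^{th/2+o(t)}$ on an open set. Expand the two components of $\psi$ in the basis \eqref{eq:wkb}, with $\re\zeta=h$. These sizes force the first to be a multiple of $\psi_-$ and the second a multiple of $\psi_+$, up to exponentially smaller terms. Hence $f'/f=-t(\eta+o(1))$. The even and odd vector fields differ by $-f/f'=(1+o(1))/(t\eta)$.

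So the differences of the local sections $tu$ converge, to $0$ or to $\pm1/\eta$. If the $tu$ were unbounded as sections of $T(D_t-S)$, dividing by their maximum would give in the limit a nonzero global section of $T(D-S)$. This bundle has degree $b-\chi<0$. Hence the $tu$ converge, and their limits are the $\tilde u_i$. Finally, the variation of the Schwarzian is $\dot Q_t=-2u'''+2Q_tu'+Q_t'u$, which gives \eqref{eq:R}.
\end{proof}

Let $X^\circ$ be the complement of $S$ and of the zeros and poles of $q$. Let $\mathcal L$ be the extension by zero to $X$ of the local system $\Z\cdot q^{-1/2}$ of vector fields on $X^\circ$. Neither depends on the limit. By Lemma \ref{lem:field}, each limit has a \emph{class} in the countable group $H^1(X,\mathcal L)$.

Consider two limits of the same class, with data $(D,\tilde u,R)$ and $(D^*,\tilde u^*,R^*)$. After a correction by local sections of $\mathcal L$, their difference is a global section
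\begin{equation}\label{eq:diff}
\tilde u-\tilde u^*\in H^0\bigl(X,\,T(\max(D,D^*)-S)\bigr).
\end{equation}
The correction is unique, since $H^0(X,\mathcal L)=0$. Sections of $\mathcal L$ do not contribute to \eqref{eq:R}. So the difference is nonzero if $R\ne R^*$.

\subsection{Step 4). The case $2b<\chi$}
\begin{lemma}\label{lem:uncount}
The differential $R$ takes uncountably many values.
\end{lemma}

\begin{proof}
For real $t$, the path $\dot Q_t/t$ is continuous for convergence in measure. It is relatively compact by Lemma \ref{lem:field}. Its cluster set is therefore connected. If this set is countable, it is a single point $R$.

Apply Lemma \ref{lem:mvt} to $Q_t-t^2R/2$ on $[t_0,2t_0]$, divide by $t_0^2$, and let $t_0\to\infty$. We get $R=2q$. Near $\mathfrak c$, formula \eqref{eq:R} reads $R=2\eta\,d(\eta\tilde u_0)$. So $\eta=d(\eta\tilde u_0)$ is exact there. But on each component of $\mathfrak c$ we have $\int\eta=\pm i\int|\eta|\ne0$.
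\end{proof}

Hence there are uncountably many limits of one class whose differences \eqref{eq:diff} are nonzero. If $2b<\chi$, the line bundle in \eqref{eq:diff} has negative degree. This contradiction proves Theorem \ref{thm:curves} in that case.

\subsection{Step 5). The case $2b=\chi$ and $n\le3$}
We first describe any infinite set of limits of one class with nonzero differences. By degree, any two of their divisors are disjoint, and \eqref{eq:diff} trivializes $T(D+D^*-S)$. So the divisors are cut out by sections $\theta$ of a single line bundle $\mathcal M$ with $\mathcal M^2=\omega(S)$, and
\begin{equation}\label{eq:pencil}
\tilde u-\tilde u^*=\frac{c}{\theta\,\theta^*},\qquad c\in\C^\times .
\end{equation}
Adding the three cyclic differences of three limits shows that their sections $\theta$ are linearly dependent. Thus all the divisors lie in one base point free pencil.

All but finitely many members of this pencil are reduced and contained in $X^\circ$. So there is a limit, along a sequence $t_j$, whose divisor is reduced and contained in $X^\circ$, and whose field $\tilde u$ has a nonzero residue at each point of that divisor.

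\emph{The motion of the critical points.} Consider any limit with $D$ reduced and contained in $X^\circ$. Near a point $p=p(t)$ of $D_t$, write $f''/f'=(x-p)^{-1}+\alpha+O(x-p)$ and $u=r_t/(x-p)+u_0+O(x-p)$. Direct expansion gives
\[Q_t=\frac3{(x-p)^2}+\frac{2\alpha}{x-p}+\alpha^2+O(x-p).\]
Comparing residues in $\partial_t\log f'=u'+uf''/f'$ gives $\dot p=-r_t\alpha-u_0$. By Cauchy's formula, $\alpha^2/t^2\to q(p)$ and $u_0\to0$, and $tr_t$ tends to the residue $r$ of $\tilde u$ in the coordinate $x$. Therefore
\begin{equation}\label{eq:speed}
\lim\dot p^{\,2}=q(p)\,r^2 .
\end{equation}

In particular, the velocities $\dot p$ are bounded when $\re t$ is large and $D_t$ is near $\lim D_{t_j}$. So the holomorphic maps $s\mapsto D_{t_j+s}$ converge on a small disc, to a family $D(s)=\sum p_i(s)$. By \eqref{eq:speed}, $p_i'(0)\ne0$. Shrink the disc so that the $p_i$ are injective, with disjoint images in $X^\circ$.

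For all but countably many $s$, the sequence $t_j+s$ defines a limit with divisor $D(s)$. Its residues $r_i(s)$ are nonzero, again by \eqref{eq:speed}. An uncountable set $I$ of these $s$ share one class, and their differences are nonzero because their poles differ. We apply the first paragraph of this step to $I$.

Let $\theta_1,\theta_2$ be the sections of two members of $I$, and put $\pi=\theta_1/\theta_2$. The value $\ell(s)=\pi(p_i(s))$ is independent of $i$ for $s\in I$, hence for all $s$. For the other members of $I$, differentiation and \eqref{eq:pencil} give
\[p_i'(s)=\frac{\ell'(s)}{\pi'(p_i)},\qquad r_i(s)=\frac{c(s)}{\pi'(p_i)\,\theta_2(p_i)^2}.\]
By \eqref{eq:speed}, the function $q/\theta_2^4$ is constant on infinitely many fibres of $\pi$. So it is a rational function of $\pi$.

\emph{The contradiction.} The poles of $q$ lie in $S\cup D$ for every limit, hence in $S$. They are simple. So $q$ is a holomorphic section of $\mathcal M^4=\omega^2(2S)$ that vanishes on $S$. It follows that $q$ is a quartic form in $\theta_1,\theta_2$, and we factor it as $q=l_1l_2l_3l_4$. Since $n\le3$, we can number the linear factors so that $l_2l_3l_4$ already vanishes on $S$. Expanding $l_1$ gives
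\[q=\varphi_1+\varphi_2,\qquad\varphi_i\in H^0\bigl(X,\omega^2(S-\operatorname{div}\theta_i)\bigr).\]

For $\varphi\in H^0(X,\omega^2(S))$, put $\Xi(\varphi)=\sum_{x\in X}\Res_x(\varphi\tilde u)$. By \eqref{eq:diff} and the residue theorem, $\Xi$ is the same for all members of $I$. Computing it with the member that has section $\theta_i$ gives $\Xi(\varphi_i)=0$. So $\Xi(q)=0$. On the other hand, Lemma \ref{lem:field} gives
\[\Xi(q)=\frac1{2\pi i}\int_{\partial X_0}\eta=\frac1{2\pi}\int_{\mathfrak c}|\eta|>0 .\]
This contradiction completes the proof of Theorem \ref{thm:curves}. \qed

\section{\bf Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:general}}
We use two facts about $\R_{\mathrm{an},\exp}$. Every definable set is a finite union of real analytic cells \cite{vdDM94}. If compact sets of dimension at most $m$ belong to one bounded definable family, then any Hausdorff limit of them is definable and has dimension at most $m$ \cite{LS04,vdD05}.

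Suppose that there are infinitely many orbits as in the theorem. Choose a normalized sequence in distinct orbits. By Proposition \ref{prop:height}, we may assume that the points $z_j\in\mathfrak X(\overline\Q)$ of the $\rho_j$ have bounded height. Their coordinates are totally real algebraic integers.

Pass to a subsequence whose Zariski closure $Z$ over $\Q$ is minimal. Then $s=\dim Z\ge1$, and each proper closed $\Q$-subvariety of $Z$ contains only finitely many $z_j$. After decreasing $\varepsilon$ and passing to a further subsequence, there are an integer $b$ satisfying \eqref{eq:steep} and a compact cube with the following property: at least $\varepsilon d$ conjugates of $z_j$ lie in the cube and have $b_\sigma=b$. The cube exists because the heights are bounded.

Let $\mathcal N$ be as in Proposition \ref{prop:def}. Let $Y_j$ be the intersection of its fibre over $U_j$ with $Z(\R)$ and the cube. If $\dim Y_j=s$, then $Y_j$ contains an open piece of $Z(\R)$ of dimension $s$, and hence an arc of an algebraic curve. There are only countably many markings, so this contradicts Theorem \ref{thm:curves}. Thus $\dim Y_j<s$.

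After passing to a subsequence, the closures of the $Y_j$ converge to a definable set $Y$ with $\dim Y<s$. We may also assume that the probability measures on the Galois orbits of the $z_j$ converge weakly to a measure $\mu$. Then $\mu(Y)\ge\varepsilon$. By analytic cell decomposition, some set $Y'=\phi([-1,1]^m)$ has measure $a>0$, where $m<s$ and $\phi$ is holomorphic near the closed polydisc of radius two.

Fix $A>0$. We claim that for large $k$ there is an integer polynomial $P$, of degree at most $k$ and with coefficients at most $e^k$, such that
\[P|_Z\ne0,\qquad |P|<e^{-Ak}\ \text{ on }Y'.\]
There are $\gtrsim k^s$ monomials of degree at most $k$ that are linearly independent on $Z$. Their combinations with integer coefficients in $[0,e^k]$ number at least $\exp(ck^{s+1})$, for some $c>0$. Composed with $\phi$, they are bounded by $e^{O(k)}$ on the polydisc of radius two. Up to an error $e^{-Ak}/3$ on $[-1,1]^m$, such a function is determined by $O(k^m)$ Taylor coefficients, each specified to precision $e^{-O(k)}$. This leaves $\exp(O(k^{m+1}))$ possibilities. Since $m<s$, two of the combinations share one, and their difference is $P$.

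For large $j$, the number $P(z_j)$ is a nonzero algebraic integer. At least a proportion $a/2$ of its conjugates are smaller than $e^{-Ak}$. Hence
\[0\le\av{\log|P(z_j^\sigma)|}\le-\tfrac a2Ak+Ck,\]
where $C$ depends only on the height bound and the embedding of $\mathfrak X$. This is false for $A>2C/a$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
\emph{The two infinite cases.} The local systems of Theorem \ref{thm:yz} have trivial determinant. They are irreducible, because the product of their four local eigenvalues is $-1$. They contain unipotents, so they are Zariski dense.

Pull them back along the double covers branched at $\{0,\infty\}$ and at $\{0,1,\lambda,\infty\}$. This gives elements of $\Mot(0,6)$ and $\Mot(1,4)$. A unipotent matrix is a rational polynomial in its square, so the trace fields do not change. Their degrees are unbounded, and the trace field is constant on each $\Mod_{g,n}$-orbit. So there are infinitely many orbits.

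\emph{The other types with $n>0$.} In all remaining types, either $\chi\le3$, or $\chi=4$ and $n\le2$. Since $\deg L_\sigma\ge1$, every non-unitary conjugate is steep. If $n>0$, no conjugate is unitary. So Theorem \ref{thm:general} applies with $\varepsilon=1$.

\emph{The types with $n=0$.} Suppose that there is a normalized sequence in distinct orbits. By Theorem \ref{thm:general}, the proportion of non-unitary conjugates tends to zero. In particular the quaternion algebra is eventually a division algebra, and only cases (a) and (b) of Section \ref{sec:height} occur. By \eqref{eq:casea}, a fixed finite generating set of $\Gamma$ moves a suitable point by
\begin{equation}\label{eq:displ}
O\Bigl(1+\sum_e\log^+(1/\tau_e^\sigma)\Bigr),
\end{equation}
where the sum runs over the necks in case (a).

We show that these quantities are uniformly integrable in $\sigma$. Write $\tau_e=|\nu-\nu^{-1}|^2$, where $\nu$ is an eigenvalue of $\rho(\gamma_e)$. It is an algebraic unit. By the Schwarz lemma its conjugates satisfy $\bigl|\log|\nu|\bigr|\lesssim1/r_e$, so its height tends to zero. Along a subsequence, $\nu$ is either constant, and there is nothing to prove, or it takes distinct values.

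In the second case we use Bilu's theorem \cite{Bil97}: the Galois orbits of distinct algebraic numbers whose heights tend to zero equidistribute on the unit circle. Since $\av{\log\tau_e^\sigma}\ge0$, for $\delta>0$ we get
\[\limsup\av{\log^+(\delta/\tau_e^\sigma)}\le\int_0^{2\pi}\log\max(4\sin^2\vartheta,\delta)\,\frac{d\vartheta}{2\pi}.\]
The right side tends to zero with $\delta$. So the sum of \eqref{eq:displ} over the non-unitary $\sigma$ is $o(d)$.

Breuillard's theorem \cite{Bre11} states that there is $\epsilon_0>0$ with the following property. If a finite set $\mathcal F\subset\GL_2(E')$, with $E'$ a number field, generates a group that is not virtually solvable, then
\[\sum_{v}\frac{[E'_v:\Q_v]}{[E':\Q]}\log^+R_v(\mathcal F)\ge\epsilon_0,\]
where $R_v$ is the joint spectral radius at the place $v$. Apply it to the image of our generating set. Finite places contribute nothing, by integrality, and neither do unitary places. We have just shown that the remaining places contribute $o(1)$. This contradicts Zariski density. \qed

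\subsection{Proof of Corollary \ref{cor:rm}}
Let the abelian scheme have real multiplication by $E'$, and let $U$ be its locus of good reduction. Its first cohomology gives $\rho\colon\pi_1(U)\to\SL_2(E')$, with nontrivial unipotent local monodromy. Some period map is nonconstant, so $U$ is hyperbolic. The corresponding Higgs bundle is stable on every finite \'etale cover, so $\rho$ is Zariski dense. By Theorem \ref{thm:main}, its trace field $E$ belongs to a finite list.

No conjugate of $\rho$ is unitary, so each has a unique Hodge structure of type $(1,0)+(0,1)$. Hence every endomorphism of the rational local system comes from the abelian scheme, up to isogeny. These endomorphisms form a central simple $E$-algebra of degree $[E':E]$, Brauer equivalent to a quaternion algebra. It is a division algebra because the generic fibre is simple. Thus $[E':E]\le2$, which bounds the dimension.

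For six bad fibres, take the elements of $\Mot(0,6)$ constructed above. They contain unipotents, so they are defined over their trace fields $E$ and preserve $\mathcal O_E$-lattices. Their period maps define semistable abelian schemes with real multiplication, of dimension $[E:\Q]$. The rational monodromy is irreducible, so the generic fibres are simple. \qed

\end{document}
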